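\documentclass[letterpaper,11pt]{article}
\usepackage[small]{titlesec}
\usepackage{theorem,amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{change}
\allowdisplaybreaks
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Mp}{{\rm Mp}}
\newcommand{\gen}{{\rm gen}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newenvironment{proof}{\vspace{1ex}\noindent{\it Proof.}\hspace{0.1em}}{\hfill\qed\vspace{2ex}}

\newtheorem{lemma}{Lemma.}[section]
\newtheorem{theorem}[lemma]{Theorem.}
\newtheorem{proposition}[lemma]{Proposition.}

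\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\thispagestyle{empty}
\begin{center}
 {\bf\Large Representations of binary forms by quinary forms}

 \vspace{3ex}
 \begin{minipage}{75ex}
 \small {\sc Abstract.} We prove an asymptotic formula, with an explicit power saving, for the number of representations of a binary quadratic form $T$ by a fixed positive definite form in five variables. For primitive representations the relative error is $O(\min(T)^{-1/8+\eps})$. Kitaoka's treatment by modular forms needs six variables, and the dynamical treatment of Einsiedler, Lindenstrauss, Mohammadi and Wieser leaves the exponent unspecified. The formula follows from a bound for the Fourier coefficients of any Siegel modular form of degree $2$ and weight $5/2$ whose constant terms vanish. For cusp forms of degree $2$, half-integral weight $k\geq5/2$ and any level, the same argument gives $a(T)\ll\det(T)^{k/2-3/8+\eps}$.
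 \end{minipage}
\end{center}

\tableofcontents

\section{Introduction}
Let $L$ be a lattice of rank $5$ with a positive definite quadratic form $Q:L\to\Z$, and put $(x,y)=Q(x+y)-Q(x)-Q(y)$. For a positive definite integral binary form $T=[n,r,m]$, with discriminant $-D$ and minimum $\mu$, let
$$
 r(L,T)=\#\{(y,x)\in L^2:\ Q(y)=n,\ (x,y)=r,\ Q(x)=m\}.
$$
Let $r^*(L,T)$ be the number of these pairs which are \emph{primitive}, i.e., which span a direct summand of $L$. Siegel's theorem \cite{Si} expresses the weighted averages $r(\gen L,T)$ and $r^*(\gen L,T)$ over the genus of $L$ as $D$ times a product of local densities. The problem is to decide how well these averages approximate the numbers attached to $L$ itself.

For lattices of larger rank, the classical approach is to estimate the Fourier coefficients of a difference of two theta series of degree $2$. This was carried out by Raghavan \cite{Ra} in rank at least $7$, under a restriction on the shape of $T$, and by Kitaoka \cite{Ki1,Ki3} in rank at least $6$. The difficulty in rank $5$ is already visible for cusp forms. The weight is $k=5/2$, so that the main term has size $D=D^{k/2-1/4}$. This is exactly the exponent that Weil's bound gives for symplectic Kloosterman sums; see \cite{Ki2}. Moreover, the difference of two theta series is in general neither cuspidal nor square-integrable.

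Rank $5$ was first reached by homogeneous dynamics. Ellenberg and Venkatesh \cite{EV} proved a local-global principle which, in this case, requires a splitting condition. Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} removed the condition and proved an asymptotic formula. They show that $r^*(L,T)/r^*(\gen L,T)=1+O(\mu^{-1/A})$ for some constant $A$, which is not computed. Their theorem holds in every codimension at least $3$, over totally real fields, and with polynomial dependence on $L$. For rank $4$, see the recent work of Kim, Wieser and Yang \cite{KWY}.

In this paper we extend the modular approach to rank $5$ and obtain an explicit exponent. Theorem \ref{quinarythm} states that
\begin{equation}\label{intro1}
 r(L,T)=r(\gen L,T)+O_{L,\eps}\big(D^{1+\eps}\mu^{-1/2}+D^{3/4+\eps}\mu^{3/8}\big)
\end{equation}
for every $T$, with no assumption on its content or discriminant, and that
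\begin{equation}\label{intro2}
 r^*(L,T)=r^*(\gen L,T)\big(1+O_{L,\eps}(\mu^{-1/8+\eps})\big).
\end{equation}
When $\mu\asymp D^{1/2}$, the error in \eqref{intro1} is $O(D^{15/16+\eps})$. We stress that \eqref{intro2} with \emph{some} positive exponent is a case of \cite{ELMW}; what is new there is the value $1/8$, which we do not claim to be optimal. Both formulas are deduced from Theorem \ref{mainthm}, which applies to all modular forms of weight $5/2$ with vanishing constant terms, whether or not they are theta series.

Theorem \ref{mainthm} also gives $a(T)\ll D^{k/2-3/8+\eps}$ for cusp forms of half-integral weight $k\geq5/2$. In integral weight and full level, Kohnen \cite{Ko1,Ko2} improved Kitaoka's saving $1/4$ to $13/36$, and Wang and Yi \cite{WY} recently reached $5/12$. The latter argument applies the Ramanujan bound to restrictions of the form to products of modular curves. In our situation these restrictions have half-integral weight, and Deligne's theorem does not bound their Fourier coefficients.

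We follow Kohnen's plan of estimating a coefficient of a Jacobi form by the norm of that form, and then estimating the norms of the Fourier--Jacobi coefficients. The first step is taken in Sect.~\ref{jacobisec}, where a truncation allows us to include forms which are not cuspidal. For the second step we use no Dirichlet series. The norm of the $m$-th Fourier--Jacobi coefficient is controlled by those $a(T)$ for which $T$ represents $m$ and $D\ll m$. After reduction, such a $T$ occurs in a Fourier--Jacobi coefficient of index $O(\sqrt m)$. This leads to a recursion, which is solved in Sect.~\ref{normsec}. The same interplay between reduction theory and the first coefficients of a Jacobi form is used, for orders of vanishing, in the theory of formal Fourier--Jacobi series \cite{Ao,BR}.

\vspace{3ex}\noindent
{\bf Notation}

\vspace{2ex}\noindent
We write $e(x)=e^{2\pi ix}$. The symbol $T=[n,r,m]$ denotes both the form $nX^2+rXY+mY^2$ and the matrix $\mat{n}{r/2}{r/2}{m}$. We put $D=D(T)=4nm-r^2$. If $T>0$, then $\mu=\mu(T)$ is its least value on $\Z^2\setminus\{0\}$. We call $T>0$ \emph{reduced} if $|r|\leq m\leq n$. In this case $\mu=m$ and $3\mu^2\leq D\leq4\mu n$.

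For $g=1,2$, let $\HH_g$ be the Siegel upper half space. Let $\Mp_{2g}(\Z)$ be the group of pairs $(\gamma,\varphi)$, where $\gamma\in\Sp_{2g}(\Z)$ and $\varphi$ is a holomorphic square root of the determinant automorphy factor of $\gamma$. Put $\theta(Z)=\sum_{x\in\Z^g}e({}^txZx)$. For $4\mid N$, the pairs $(\gamma,\theta(\gamma Z)/\theta(Z))$ with $\gamma\equiv1\bmod N$ form a normal subgroup $\Gamma(N)^*$. By a \emph{representation of level $N$} we mean a unitary representation $\rho$ of $\Mp_{2g}(\Z)$ on a finite-dimensional space $V$ which is trivial on $\Gamma(N)^*$ and satisfies $\rho(1,-1)=-1$. The norm on $V$ is denoted by $|\cdot|$.

Throughout, $k\geq5/2$ is half an odd integer and $\kappa=k-1/2$. The number $\eps>0$ is arbitrarily small and may change from line to line.

\section{Jacobi forms and Kloosterman sums}\label{jacobisec}
In this section implied constants depend only on $k$, $N$ and $\eps$. Let $(\rho,V)$ be a representation of $\Mp_2(\Z)$ of level $N$. Let $\phi$ be a holomorphic $V$-valued Jacobi form of weight $k$, integral index $M\geq1$ and type $\rho$. Put $q=4MN$. As in \S5 of \cite{EZ}, we have the theta decomposition
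$$
 \phi(\tau,z)=\sum_{s\bmod2M}h_s(\tau)\sum_{t\equiv s\,(2M)}e\Big(\frac{t^2\tau}{4M}+tz\Big),\qquad
 h_s(\tau)=\sum_{0\leq\nu\in q^{-1}\Z}c(\nu,s)e(\nu\tau).
$$
The theta functions transform by the Weil representation $\omega$ on $\C[\Z/2M\Z]$, whose standard basis we denote by $\mathbf e_s$. Hence $h=\sum_sh_s\otimes\mathbf e_s$ is a modular form of weight $\kappa$ for the unitary representation $\sigma=\rho\otimes\bar\omega$, which factors through $\SL_2(\Z/q\Z)$. Let $U$ be the group generated by $\mat1101$. It preserves each of the subspaces $V\otimes\mathbf e_s$.

\begin{lemma}\label{weillemma}
 If the lower left entry of $\gamma$ is $c$, then all entries of the matrix $\omega(\gamma)$ have absolute value at most $\beta(c):=(\gcd(2M,c)/2M)^{1/2}$.
\end{lemma}
\begin{proof}
Define operators by $A_1\mathbf e_s=\mathbf e_{s+1}$ and $A_2\mathbf e_s=e(s/2M)\mathbf e_s$. The Weil representation normalizes the group generated by these operators and the scalars. Modulo scalars it acts by the standard linear action, as one checks on the two generators of $\Mp_2(\Z)$. Thus $\omega(\gamma)A_2\omega(\gamma)^{-1}$ is a scalar multiple of $A_1^{\pm c}A_2^j$ for some $j$. The unit vector $\omega(\gamma)\mathbf e_s$ is an eigenvector of this unitary operator. The absolute values of its coordinates are therefore constant on the cosets of the subgroup generated by $c$, which has $2M/\gcd(2M,c)$ elements.
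\end{proof}

Write $\tau=x+iy$ and $j_\gamma(\tau)=(c\tau+d)/|c\tau+d|$ for $\gamma=\mat abcd$. The function $H=y^{\kappa/2}h$ satisfies
\begin{equation}\label{transf}
 H(\gamma\tau)=j_\gamma(\tau)^\kappa\sigma(\gamma)H(\tau)\qquad(\gamma\in\SL_2(\Z)).
\end{equation}
With $c_0=\sum_sc(0,s)\otimes\mathbf e_s$, define
$$
 E(\tau)=\frac12\sum_{\substack{\gamma\in U\backslash\SL_2(\Z)\\ \im\gamma\tau>1}}
 j_\gamma(\tau)^{-\kappa}(\im\gamma\tau)^{\kappa/2}\sigma(\gamma)^{-1}c_0,\qquad H^*=H-E.
$$
Both functions satisfy \eqref{transf}. On the standard fundamental domain $\mathcal F$, the function $H^*$ equals $y^{\kappa/2}(h-c_0)$ for $y>1$ and $H$ for $y\leq1$. We measure the size of $\phi$ by
$$
 B(\phi)=\int_{\mathcal F}|H^*(\tau)|^2\,\frac{dx\,dy}{y^2},\qquad C(\phi)=\sum_{s\bmod2M}|c(0,s)|.
$$

\begin{proposition}\label{jacobiprop}
 Let $B=B(\phi)$ and $C=C(\phi)$.
 \begin{enumerate}
  \item[i)] We have
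  $$
   B\ll C^2+\sum_{\nu>0}\sum_{s\bmod2M}|c(\nu,s)|^2\nu^{1-\kappa}e^{-\nu}.
  $$
  \item[ii)] Let $Y\geq2$. There are numbers $u(\nu,s)\geq0$ with $\sum_{\nu,s}u(\nu,s)\ll B$ such that
  $$
   |c(\nu,s)|^2\ll Y^\kappa u(\nu,s)+(MY)^\eps C^2M^{-1}Y^{2\kappa-2}\qquad(0<\nu\leq Y).
  $$
  \item[iii)] For $\nu\geq2$,
  $$
   |c(\nu,s)|\ll(M\nu)^\eps\Big(B^{1/2}\nu^{(\kappa-1)/2}(1+\nu/M)^{1/4}+CM^{-1/2}\nu^{\kappa-1}\Big).
  $$
 \end{enumerate}
\end{proposition}
\begin{proof}
i) Enlarge $\mathcal F$ to the strip $|x|\leq1/2$, $y\geq\sqrt3/2$. Since $|h-c_0|$ has period $1$, Parseval's identity gives
$$
 B\ll|c_0|^2+\sum_{\nu>0}\sum_s|c(\nu,s)|^2\int_{\sqrt3/2}^\infty y^{\kappa-2}e^{-4\pi\nu y}\,dy.
$$
The integral is $O(\nu^{1-\kappa}e^{-\nu})$, because $\kappa\geq2$.

ii) Let $0<y\leq1$. Only terms with $0<|c|\leq y^{-1/2}$ occur in $E(x+iy)$. By Lemma \ref{weillemma}, each component of $\sigma(\gamma)^{-1}c_0$ has norm at most $\beta(c)C$. Splitting the sum over $d$ into residue classes modulo $c$, we get
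\begin{align*}
 \int_0^1|E_s(x+iy)|\,dx&\leq C\sum_{1\leq c\leq y^{-1/2}}\beta(c)\,c\int_\R\frac{y^{\kappa/2}\,dx}{c^\kappa(x^2+y^2)^{\kappa/2}}\\
 &\ll(M/y)^\eps CM^{-1/2}y^{1-\kappa/2}.
\end{align*}
Put $c^*(\nu,s;y)=q^{-1}\int_0^qH^*_s(x+iy)e(-\nu x)\,dx$. As $|E_s|$ has period $1$, it follows that
\begin{equation}\label{split}
 c(\nu,s)y^{\kappa/2}e^{-2\pi\nu y}=c^*(\nu,s;y)+O\big((M/y)^\eps CM^{-1/2}y^{1-\kappa/2}\big).
\end{equation}
This gives the asserted inequality with $u(\nu,s)=\int_{1/Y}^{2/Y}|c^*(\nu,s;y)|^2\,dy/y$. Every $\SL_2(\Z)$-orbit has $O(Y)$ points in the region $0\leq x<1$, $y\geq1/Y$; see Lemma 2.10 of \cite{Iw2}. Hence
$$
 \sum_{\nu,s}u(\nu,s)\leq\frac2Y\int_{1/Y}^{2/Y}\int_0^1|H^*|^2\,\frac{dx\,dy}{y^2}\ll B.
$$

iii) We may assume $c(\nu,s)\neq0$. Let $v$ be the unit vector $|c(\nu,s)|^{-1}c(\nu,s)\otimes\mathbf e_s$; it satisfies $\sigma(\mat1101)v=e(\nu)v$. Let $f(\tau)=e(\nu x)$ if $1\leq\nu y\leq2$, and $f(\tau)=0$ otherwise. The Poincar\'e series
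$$
 P(\tau)=\sum_{\gamma\in U\backslash\SL_2(\Z)}j_\gamma(\tau)^{-\kappa}f(\gamma\tau)\sigma(\gamma)^{-1}v
$$
satisfies \eqref{transf} and is bounded with compact support on $\mathcal F$. Unfolding gives
$$
 \langle H^*,P\rangle=2\int_{1/\nu}^{2/\nu}\langle c^*(\nu,s;y)\otimes\mathbf e_s,v\rangle\,\frac{dy}{y^2}.
$$
By \eqref{split} and the Cauchy--Schwarz inequality,
$$
 |c(\nu,s)|\,\nu^{1-\kappa/2}\ll B^{1/2}\|P\|+(M\nu)^\eps CM^{-1/2}\nu^{\kappa/2}.
$$
It is therefore enough to prove
\begin{equation}\label{Pnorm}
 \|P\|^2\ll(M\nu)^\eps\,\nu\big(1+(\nu/M)^{1/2}\big).
\end{equation}
We unfold $\langle P,P\rangle$ and arrange the remaining sum by double cosets modulo $U$. The terms with $c=0$ contribute $O(\nu)$. The others contribute $2\sum_{c\neq0}K(c)I(c)$, where
\begin{align*}
 K(c)&=\sum_{\substack{a,d\bmod c\\ ad\equiv1\,(c)}}\big\langle v,\sigma(\mat abcd)v\big\rangle\,e\Big(\frac{\nu(a+d)}c\Big),\\
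 I(c)&=\int_{\HH_1}\Big(\frac{c\tau}{|c\tau|}\Big)^{-\kappa}f\Big(\frac{-1}{c^2\tau}\Big)\overline{f(\tau)}\,\frac{dx\,dy}{y^2}.
\end{align*}
The summand of $K(c)$ does not depend on the choice of representatives $a,d$. On the support of the last integrand we have $c^2|\tau|^2\leq\nu y\leq2$. Hence $I(c)\ll\nu/|c|$, and $I(c)=0$ for $|c|>2\nu$.

Write $|c|=c_1c_2$, where every prime factor of $c_1$ divides $q$ and $\gcd(c_2,q)=1$. Let $a,d$ run modulo $qc$ instead of $c$, and divide by $q^2$. The residue of $\mat abcd$ modulo $q$ is determined by $a,d$ modulo $qc_1$. By the Chinese remainder theorem, $K(c)$ is thus $q^{-2}$ times the product of two sums. The first has at most $q^2c_1$ terms, each of absolute value at most $\beta(c)\leq(c_1/2M)^{1/2}$. The second is a classical Kloosterman sum $S(\ell,\ell;c_2)$, where $\ell$ is a unit multiple of the integer $q\nu$ modulo $c_2$. By Weil's bound,
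$$
 \sum_{0<|c|\leq2\nu}\frac{|K(c)|}{|c|}\ll M^{-1/2}\sum_{c_1\leq2\nu}c_1^{1/2}\sum_{c_2\leq2\nu/c_1}\frac{\gcd(q\nu,c_2)^{1/2}}{c_2^{1/2-\eps}}\ll(M\nu)^\eps(\nu/M)^{1/2}.
$$
In the last step we used that there are $O((q\nu)^\eps)$ possible values of $c_1$. This proves \eqref{Pnorm}.
\end{proof}

\section{Fourier--Jacobi coefficients and reduction theory}\label{reductionsec}
Let $(\rho,V)$ now be a representation of $\Mp_4(\Z)$ of level $N$. A \emph{modular form of degree $2$ and weight $k$} is a holomorphic function $F:\HH_2\to V$ such that $F(\gamma Z)=\varphi(Z)^{2k}\rho(\gamma,\varphi)F(Z)$ for all $(\gamma,\varphi)\in\Mp_4(\Z)$. A scalar-valued form for $\Gamma(N)^*$ is one coordinate of such a function, namely of the vector of all its translates. By the Koecher principle,
$$
 F(\mat\tau zz{\tau'})=\sum_{T=[n,r,m]\geq0}a(T)e(n\tau+rz+m\tau')=\sum_{m\geq0}\phi_m(\tau,z)e(m\tau').
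$$
Here, and until the end of Sect.~\ref{mainsec}, the entries $n,r,m$ run through $N^{-1}\Z$, and implied constants depend on $F$ and $\eps$. Since $\rho$ is unitary, $|a(T)|$ depends only on the $\GL_2(\Z)$-class of $T$. We will also use the standard fact that $|a(T)|$ is bounded by a fixed power of $D$ for $T>0$; see \cite{AZ}. We consider two cases.
\begin{itemize}
 \item \emph{Case A}: $F$ is a cusp form, i.e., $a(T)=0$ whenever $D=0$.
 \item \emph{Case B}: $k=5/2$ and $a([0,0,0])=0$.
\end{itemize}
For $m>0$, the function $\phi_m(\tau,Nz)$ is a Jacobi form as in Sect.~\ref{jacobisec}, of index $M=N^2m$. Its coefficients are given by
\begin{equation}\label{dictionary}
 c(D/4m,Nr)=a([n,r,m]).
\end{equation}
We denote its two invariants by $B(m)$ and $C(m)$.

\begin{lemma}\label{Clemma}
 In Case A we have $C(m)=0$. In Case B we have $C(m)\ll m^{1+\eps}$.
\end{lemma}
\begin{proof}
The first assertion is clear. In Case B, the series $\sum_ma([0,0,m])e(m\tau')$ is a vector-valued cusp form of weight $5/2$ and level $N$. The classical bound
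\begin{equation}\label{salie}
 b(m)\ll m^{1+\eps}
\end{equation}
holds for the coefficients $b(m)$ of any cusp form of weight $5/2$ on a congruence subgroup; see \cite{Iw1}. Now a singular form $[n,r,m]$ equals $m_0(gX+fY)^2$, with coprime integers $g$ and $f>0$, and is equivalent to $[0,0,m_0]$. Here $m_0=m/f^2\in N^{-1}\Z$, and $Nr$ modulo $2M$ is determined by $g$ modulo $Nf$. Hence
$$
 C(m)\ll\sum_{f^2\mid Nm}f\,(m/f^2)^{1+\eps}\ll m^{1+\eps},
$$
as asserted.
\end{proof}

Let $\RR$ be the set of reduced forms with coefficients in $N^{-1}\Z$. For $T\in\RR$, let $R_T(m)$ be the number of primitive vectors of $\Z^2$ at which $T$ takes the value $m$. Uniformly in $T$,
\begin{equation}\label{binary}
 R_T(m)\ll m^\eps,\qquad\sum_{m\leq t}R_T(m)\ll1+tD^{-1/2}.
\end{equation}
Indeed, if $T=[n,r,\mu]$ takes the value $m$ at $(x,y)$, then $\mu\leq m$ and $(2\mu y+rx)^2+Dx^2=4\mu m$. After multiplication by $N^2$, the first estimate follows from the divisor bound in $\Q(\sqrt{-D})$. For the second, either the ellipse $T\leq t$ contains at most two primitive vectors, or it contains two independent lattice vectors. In the latter case its number of lattice points is bounded by a multiple of its area.

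\begin{lemma}\label{descentlemma}
 For $m>0$,
 \begin{equation}\label{descent}
  B(m)\ll C(m)^2+m^{\kappa-1}\sum_{T\in\RR}R_T(m)\,|a(T)|^2D^{1-\kappa}e^{-D/4m}.
 \end{equation}
\end{lemma}
\begin{proof}
By \eqref{dictionary}, the pairs $(\nu,s)$ in Proposition \ref{jacobiprop} i) correspond to the positive definite forms $[n,r,m]$, modulo the substitutions $Y\mapsto Y+\lambda X$ with $\lambda\in N\Z$. Each such form is ${}^tGTG$ with $T\in\RR$ and $G\in\GL_2(\Z)$. There are $R_T(m)$ possibilities for the second column of $G$. Given this column, there are at most $2N$ possibilities for the first column, modulo $N$ times the second.
\end{proof}

\begin{lemma}\label{ascentlemma}
 Let $R\geq1$, and let $\mathcal T$ be a set of forms in $\RR$ with $D\leq R$. Let $n_{\mathcal T}(\mu)$ be the number of elements of $\mathcal T$ with minimum $\mu$, and put $S(X)=\sum_{0<m\leq X}m^{-\kappa}B(m)$. Then
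 \begin{equation}\label{ascent}
  \sum_{T\in\mathcal T}|a(T)|^2\ll R^\kappa S(\sqrt R)+R^{2+\eps}\sum_{0<\mu\leq\sqrt R}\frac{n_{\mathcal T}(\mu)}\mu.
 \end{equation}
 In Case A the second term may be omitted.
\end{lemma}
\begin{proof}
Only minima $\mu\leq\sqrt{R/3}$ occur. Distinct reduced forms with minimum $\mu$ give distinct pairs $(\nu,s)$ for $\phi_\mu$, and $\nu\leq R/\mu$. Apply Proposition \ref{jacobiprop} ii) with $Y=2+R/\mu\ll R/\mu$. The forms with minimum $\mu$ then contribute
$$
 \ll(R/\mu)^\kappa B(\mu)+n_{\mathcal T}(\mu)\,R^\eps C(\mu)^2\mu^{-1}(R/\mu)^{2\kappa-2}.
$$
Now use Lemma \ref{Clemma}, recalling that $\kappa=2$ in Case B.
\end{proof}

\section{Norms of the Fourier--Jacobi coefficients}\label{normsec}
We first play the last two lemmas against each other to bound $B(m)$ on average.

\begin{lemma}\label{meanlemma}
 For $X\geq1$, we have $S(X)\ll X^{1+\eps}$ in Case A and $S(X)\ll X^{3/2+\eps}$ in Case B.
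\end{lemma}
\begin{proof}
By \eqref{binary}, the range $t/2<m\leq t$ contributes
$$ \ll(1+tD^{-1/2})\,t^{-1}e^{-D/8t}\ll D^{-1/2}
$$
to $\sum_mR_T(m)m^{-1}e^{-D/8m}$. Multiplying \eqref{descent} by $m^{-\kappa}$ and summing over $m\leq X$, we therefore obtain, in both cases,
\begin{equation}\label{Sbound}
 S(X)\ll X^{1+\eps}+X^\eps\sum_{T\in\RR}|a(T)|^2D^{1/2-\kappa}e^{-D/8X}.
\end{equation}
Let $W(R)$ be the sum of $|a(T)|^2$ over all $T\in\RR$ with $D\leq R$. Call a number $w\geq k$ \emph{admissible} if $W(R)\ll R^{w+\eps}$ for $R\geq1$. Admissible numbers exist, since the coefficients have polynomial growth. If $w$ is admissible, then \eqref{Sbound} implies
\begin{equation}\label{Sw}
 S(X)\ll X^{w+1-k+\eps}.
\end{equation}
There are $O(R)$ reduced forms with $D\leq R$ and given minimum $\mu$, because $|r|\leq\mu$ and $n\ll R/\mu$. Substituting \eqref{Sw} into \eqref{ascent}, we find that $W(R)\ll R^{(w+k)/2+\eps}$ in Case A. In Case B the same holds with an additional term $R^{3+\eps}$.

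Thus $(w+k)/2$ is admissible in Case A, and $\max(3,(w+k)/2)$ is admissible in Case B. By iteration, $k$ is admissible in Case A and $3$ is admissible in Case B. The lemma follows from \eqref{Sw}.
\end{proof}

In Case B, the estimate $W(R)\ll R^{3+\eps}$ is too weak to be inserted directly into \eqref{descent}. We have to use that few forms with small minimum represent a given $m$.

\begin{lemma}\label{countlemma}
 Let $R\geq1$. The number of $T\in\RR$ with $D\asymp R$, $R_T(m)\neq0$ and given minimum $\mu\neq m$ is
 $$
  \ll m^\eps\big((m\mu)^{1/2}+mR^{-1/2}\big).
 $$
\end{lemma}
\begin{proof}
Suppose that $nx^2+rxy+\mu y^2=m$ with $\gcd(x,y)=1$. Then $\mu<m$ and $x\neq0$. Since $T$ is reduced, $nx^2+\mu y^2\leq2m$. Hence $|y|\ll(m/\mu)^{1/2}$ and $|x|\ll(m\mu/R)^{1/2}$. Given $x$ and $y$, the equation determines the integer $Nr$ modulo $x$, and then $r$ determines $n$. So the number in question is
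$$
 \ll(m/\mu)^{1/2}\sum_{1\leq x\ll(m\mu/R)^{1/2}}\Big(\frac\mu x+1\Big),
$$
which gives the assertion.
\end{proof}

\begin{proposition}\label{normprop}
 We have $B(m)\ll m^{k+\eps}$ in Case A and $B(m)\ll m^{11/4+\eps}$ in Case B.
\end{proposition}
\begin{proof}
Let $R$ run through $1,2,4,\ldots$. Let $W_m(R)$ be the sum of $|a(T)|^2$ over the $T\in\RR$ with $R_T(m)\neq0$ and $R/2<D\leq R$; for $R=1$ we allow all $D\leq1$. By \eqref{binary} and \eqref{descent},
\begin{equation}\label{dyadic}
 B(m)\ll C(m)^2+m^{\kappa-1+\eps}\sum_RR^{1-\kappa}e^{-R/8m}\,W_m(R).
\end{equation}
In Case A, Lemmas \ref{ascentlemma} and \ref{meanlemma} give $W_m(R)\ll R^{\kappa+1/2+\eps}$, whence $B(m)\ll m^{\kappa+1/2+\eps}$.

In Case B, we apply Lemma \ref{countlemma} to the terms of \eqref{ascent} with $\mu\neq m$, and the trivial bound $O(R)$ to the number of forms with $\mu=m$. Together with Lemma \ref{meanlemma}, this yields
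$$
 W_m(R)\ll(mR)^\eps\big(R^{11/4}+m^{1/2}R^{9/4}+mR^{3/2}+m^{-1}R^3\big).
$$
The four terms contribute $m^{11/4}$, $m^{11/4}$, $m^{5/2}$ and $m^2$ to \eqref{dyadic}, up to a factor $O(m^\eps)$. Finally, $C(m)^2\ll m^{2+\eps}$.
\end{proof}

\section{Bounds for Fourier coefficients}\label{mainsec}
We can now prove our main result on modular forms.

\begin{theorem}\label{mainthm}
 Let $F$ be a modular form of degree $2$, half-integral weight $k\geq5/2$ and arbitrary level, as in Sect.~\ref{reductionsec}. Let $T>0$ have minimum $\mu$, and put $D=4\det(T)$.
 \begin{enumerate}
  \item[i)] If $F$ is a cusp form, then
  $$
   |a(T)|\ll_{F,\eps}\mu^{1/4}D^{k/2-1/2+\eps}\ll D^{k/2-3/8+\eps}.
  $$
  \item[ii)] If $k=5/2$ and $a([0,0,0])=0$, then
  $$
   |a(T)|\ll_{F,\eps}D^{1+\eps}\mu^{-1/2}+D^{3/4+\eps}\mu^{3/8}\ll D^{1+\eps}\mu^{-1/8}.
  $$
 \end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $T$ is reduced. Then $a(T)$ is a coefficient of $\phi_\mu$ with $\nu=D/4\mu\geq3\mu/4$. In particular, $\nu\geq2$ with finitely many exceptions, and $1+\nu/M\ll\nu/\mu$. Proposition \ref{jacobiprop} iii) gives
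$$
 |a(T)|\ll D^\eps\Big(D^{\kappa/2-1/4}\mu^{-\kappa/2}B(\mu)^{1/2}+D^{\kappa-1}\mu^{1/2-\kappa}C(\mu)\Big).
$$
Now substitute Proposition \ref{normprop} and Lemma \ref{Clemma}, and use $\mu\ll D^{1/2}$.
\end{proof}

\noindent{\bf Remarks:}
\begin{enumerate}
 \item[i)] For a scalar-valued form, the hypothesis in part ii) means that its value at every zero-dimensional cusp is zero. No condition is imposed at the one-dimensional cusps.
 \item[ii)] For cusp forms of weight $5/2$, part i) gives the stronger bound $D^{1+\eps}\mu^{-1/4}$.
\end{enumerate}

\section{Representations by quinary forms}
We return to the notation of the introduction. Thus $T$ is a positive definite integral binary form, and implied constants depend on $L$ and $\eps$.

\begin{theorem}\label{quinarythm}
 Let $L$ be a positive definite quadratic lattice of rank $5$.
 \begin{enumerate}
  \item[i)] For every $T$,
  $$
   r(L,T)=r(\gen L,T)+O\big(D^{1+\eps}\mu^{-1/2}+D^{3/4+\eps}\mu^{3/8}\big).
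  $$
  \item[ii)] If $T$ is primitively represented by $L_p=L\otimes\Z_p$ for every prime $p$, then
  $$
   r^*(L,T)=r^*(\gen L,T)\big(1+O(\mu^{-1/8+\eps})\big).
  $$
 \end{enumerate}
\end{theorem}

Part ii) will follow from part i) as long as $D$ is bounded by a power of $\mu$. In the remaining range we represent the shortest vector first, by a standard argument.

Fix $m\geq1$, and consider pairs $(L',x)$, where $L'\in\gen L$ and $x\in L'$ is primitive with $Q(x)=m$. Two pairs have the same \emph{type} if they become isometric over $\Z_p$ for every $p$. For each type $\mathfrak t$ that occurs, let $n_{\mathfrak t}(L')$ be the number of $x$ such that $(L',x)$ has type $\mathfrak t$. For $T=[n,r,m]$, let $r(L',x;T)$ be the number of $y\in L'$ with $Q(y)=n$ and $(x,y)=r$. Let $r^*(L',x;T)$ count those $y$ for which $(y,x)$ is a primitive pair.

\begin{lemma}\label{typelemma}
 The following hold.
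 \begin{enumerate}
  \item[i)] There are numbers $\bar n_{\mathfrak t}>0$, independent of $L'$, such that $n_{\mathfrak t}(L')=\bar n_{\mathfrak t}(1+O(m^{-1/2+\eps}))$.
  \item[ii)] If $(L',x')$ and $(L'',x'')$ have the same type, then
  $$
   r^*(L',x';T)-r^*(L'',x'';T)\ll m^4D^{3/4+\eps}.
  $$
 \end{enumerate}
\end{lemma}
\begin{proof}
i) There is an integer $N_0$, divisible by $2\det L$ and depending only on $L$, with the following property: two primitive vectors of $L_p$ which have the same norm and are congruent modulo $N_0L_p$ lie in the same ${\rm O}(L_p)$-orbit. For $p\nmid2\det L$ this is Witt's theorem for unimodular lattices. For the other $p$, take a primitive $x_0$, and $w$ with $(x_0,w)\neq0$. The map $(g,t)\mapsto g(x_0+tw)$ from ${\rm O}(L_p)\times\Q_p$ is a submersion at $(1,0)$, and $t\mapsto Q(x_0+tw)$ is injective near $0$. Hence orbits near $x_0$ are determined by the norm, and the property follows by compactness.

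Thus $n_{\mathfrak t}(L')$ counts the primitive vectors of norm $m$ in certain classes modulo $N_0L'$. Apply Siegel's theorem with congruence conditions, the bound \eqref{salie}, and M\"obius inversion at the primes not dividing $N_0$. This gives $n_{\mathfrak t}(L')=\bar n_{\mathfrak t}+O(m^{1+\eps})$, where $\bar n_{\mathfrak t}$ is a constant multiple of $m^{3/2}$ times a product of local densities depending only on $\mathfrak t$. These densities are positive. They are $1+O(p^{-2})$ for $p\nmid N_0$, and they are bounded below for $p\mid N_0$ by Hensel's lemma. So $\bar n_{\mathfrak t}\gg m^{3/2}$.

ii) The series $\sum_{y\in L'+\delta}e(Q(y)\tau+(x',y)z)$, where $\delta$ runs through the discriminant group of $L'$, form a vector-valued Jacobi form of weight $5/2$ and index $m$. The local isometries identify the discriminant groups of $L'$ and $L''$. Let $\phi$ be the difference of the two Jacobi forms. The terms with $\nu=0$ come from the vectors $y\in\Q x'$, respectively $y\in\Q x''$, and these correspond under the local isometries. Hence $C(\phi)=0$.

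Taking $|s|\leq m$, we have trivially $|c(\nu,s)|\ll(\nu+m)^{5/2}$. So $B(\phi)\ll m^8$ by Proposition \ref{jacobiprop} i). Use Proposition \ref{jacobiprop} iii) for $\nu\geq2$, and the trivial bound for $\nu<2$. This proves the asserted estimate with $r$ in place of $r^*$.

A pair $(y,x)$ is primitive if and only if $y$ is primitive in $L'/\Z x$. Writing $y=gy_1+jx$, we see that
$$
 r^*(L',x;T)=\sum_{g^2\mid D}\text{\rm M\"ob}(g)\sum_{j=0}^{g-1}r(L',x;T_{g,j}).
$$
Here M\"ob is the M\"obius function, and $T_{g,j}$ is a form depending only on $T,g,j$, with last coefficient $m$ and $D(T_{g,j})=D/g^2$. Non-integral forms contribute zero. Since $\sum_{g^2\mid D}g\,(D/g^2)^{3/4+\eps}\ll D^{3/4+\eps}$, the assertion follows.
\end{proof}

We can now give the \emph{proof of Theorem \ref{quinarythm}}. The series with Fourier coefficients $r(L',T)$ is a modular form of weight $5/2$ for some $\Gamma(N)^*$. The constant terms of its translates are Gauss sums which depend only on the genus of $L'$; see \cite{AZ,Ki3}. Hence Theorem \ref{mainthm} ii) applies to the vector of translates of the form with coefficients $r(L,T)-r(\gen L,T)$. This proves i).

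For ii), we first note that
\begin{equation}\label{lower}
 r^*(\gen L,T)\gg D^{1-\eps}.
\end{equation}
Indeed, by Siegel's theorem the left hand side is a constant multiple of $D\prod_p\alpha_p^*$, where the primitive local densities $\alpha_p^*$ are positive by assumption. For $p\nmid2\det L$, counting modulo $p$ gives $\alpha^*_p=1-p^{-4}$ if $p\nmid D$, and $\alpha_p^*\geq(1-p^{-4})(1-p^{-1})$ if $p\mid D$. For $p\mid2\det L$, Hensel's lemma gives a lower bound depending only on $L$.

Assume that $D\leq\mu^{30}$. Every representation of $T$ extends to a primitive representation of a unique lattice $\Lambda\supset\Z^2$. By M\"obius inversion,
$$
 r^*(L',T)=\sum_\Lambda\pi(\Lambda/\Z^2)\,r(L',T|_\Lambda),
$$
where $\pi$ is the M\"obius function of finite abelian groups. It vanishes unless $\Lambda/\Z^2\cong\Z/a\times\Z/ab$ with $ab$ squarefree. In this case $|\pi|=a$, and there are $O(b^{1+\eps})$ such $\Lambda$. So the sum of $|\pi|$ over the lattices of index $g$ is $O(g^{1+\eps})$. Such a lattice contributes only if $T|_\Lambda$ is integral, which forces $g^2\mid D$. Its minimum is at least $\mu/g^2$. By i),
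$$
 r^*(L,T)-r^*(\gen L,T)\ll D^\eps\sum_{g^2\mid D}g\cdot\frac D{g^2}\cdot\Big(\frac\mu{g^2}\Big)^{-1/8}\ll D^{1+\eps}\mu^{-1/8}.
$$
In view of \eqref{lower} and $D\leq\mu^{30}$, this proves ii) in the present case.

Assume that $D>\mu^{30}$. We may suppose that $\mu$ is large, since $r^*(L,T)\ll r^*(\gen L,T)$. Take $T$ reduced, so that $m=\mu$. Choose a pair $(L_{\mathfrak t},x_{\mathfrak t})$ of each type, and put
$$
 G=\sum_{\mathfrak t}\bar n_{\mathfrak t}\,r^*(L_{\mathfrak t},x_{\mathfrak t};T).
$$
Each $L'\in\gen L$ has $O(\mu^2)$ vectors of norm $\mu$. Since the terms of $G$ are non-negative, Lemma \ref{typelemma} gives
$$
 r^*(L',T)=G\big(1+O(\mu^{-1/2+\eps})\big)+O(\mu^6D^{3/4+\eps}).
$$
By averaging, the same formula holds for $r^*(\gen L,T)$. Moreover, \eqref{lower} and $D>\mu^{30}$ imply $\mu^6D^{3/4+\eps}\ll\mu^{-1}r^*(\gen L,T)$. Hence $r^*(L,T)=r^*(\gen L,T)(1+O(\mu^{-1/2+\eps}))$. This concludes the proof of Theorem \ref{quinarythm}.\qed

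\end{document}
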